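\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{open}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\renewcommand{\subset}{\subseteq}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{Borel and measurable divisions of the sphere into congruent pieces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Conley, Marks and Unger showed that for every $n \geq 3$ the $2$-sphere can be
partitioned into $n$ rotationally congruent sets with the Baire property. We
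show that the sets can be taken to be Borel whenever $n \geq 6$ is composite,
and to be both Lebesgue and Baire measurable when $n$ is $4$ or $5$. For these
$n$ this answers a question of Wagon, and the Borel divisions, which need no
axiom of choice, answer a question of Mycielski. We begin with a division that
fails on a small set, and use symmetries of its pieces to alter the rotations
so that the failure can be repaired. The cases $n=3$ and $n \geq 7$ prime
remain open.
\end{abstract}

\maketitle

\section{Introduction}

Many decompositions that were first obtained from the axiom of choice are now
known to exist with regular pieces. Examples are the Banach--Tarski paradox
with Baire measurable pieces \cite{DF}, Lebesgue measurable equidecompositions
of subsets of the sphere \cite{GMP}, and Borel circle squaring \cite{MU}. Here
we study the problem of cutting the sphere into congruent parts.

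Say that $\Sph^2$ is \define{$n$-divisible} if there are a set $A$ and rotations
$g_1,\ldots,g_n \in \SO_3$ such that $g_1A, \ldots, g_nA$ partition $\Sph^2$.
Since every rotation has a fixed point, $\Sph^2$ is not $2$-divisible. Robinson
\cite{R} used the axiom of choice to divide it into any number $n \geq 3$ of
pieces. Mycielski \cite{My} asked whether choice can be avoided. Wagon
\cite[Question 4.15]{W} asked whether the pieces can be Lebesgue measurable,
singling out $n=3$. Cutting the sphere into $n$ lunes does not answer either
question, because nothing can be done with the two poles.

Divisibility is an instance of an \define{abstract system of congruences}, that
is, an equivalence relation on the nonempty proper subsets of
$\{0,\ldots,n-1\}$ which respects complements. A realization is a partition
$A_0,\ldots,A_{n-1}$ in which equivalent sets of indices give congruent unions.
A system is \define{non-complementing} if no set is equivalent to its
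complement. It is \define{non-expanding} if no chain of equivalences and
inclusions leads from a set to one of its proper subsets. For Baire category the
situation is completely understood; see also the earlier work of Dougherty
\cite{D}.

\begin{thm}[{Conley--Marks--Unger \cite[Theorem 1.2]{CMU}}]\label{cmu}
An abstract system of congruences has a realization on $\Sph^2$ by rotations and
nonmeager Baire measurable pieces if and only if it is non-complementing and
non-expanding. In particular, $\Sph^2$ is $n$-divisible with Baire measurable
pieces for all $n \geq 3$.
\end{thm}

For Lebesgue measure the results since then have been negative. Conley, Greb\'ik
and Pikhurko \cite{CGP} proved that generic rotations admit no measurable
division, and that rotations generating a finite group admit no division at all.
The first of these results was extended to partially generic tuples in
\cite{GIP}. To our knowledge, no Lebesgue measurable division of $\Sph^2$ was
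known for any $n \geq 3$. We prove the following strengthenings of the
divisibility statement in Theorem~\ref{cmu}.

\begin{thm}\label{borel}
If $n \geq 6$ is composite, then $\Sph^2$ is $n$-divisible with Borel pieces.
\end{thm}

\begin{thm}\label{measurable}
If $n$ is $4$ or $5$, then $\Sph^2$ is $n$-divisible with pieces that are both
Lebesgue measurable and Baire measurable.
\end{thm}

Every selection in the proof of Theorem~\ref{borel} is made from a finite set of
points or from an explicitly enumerated countable set, so the axiom of choice is
not needed. The standard way of lifting a division from $\Sph^d$ to $\Sph^{d+2}$
(see \cite{CGP}) preserves Borel sets. Hence Theorem~\ref{borel} holds for all
spheres of positive dimension.

Each proof starts from a set $P$ whose translates by elements of a finite group
$K$ partition the sphere up to a null set. We arrange that $P$, or a union of
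some of its translates, is also preserved by a rotation outside $K$. Such
symmetries let us change the rotations without changing the pieces, and the new
rotations generate an infinite group. If they are chosen carefully, the errors at
the poles can be pushed to infinity along their orbits.

For even $n$ the set $P$ is a lune, and for odd composite $n$ it is a pair of
antipodal rhombi. These tilings, and the idea of turning over part of one, are
familiar from the study of earth map tilings; see \cite{CLY}. For $n=4,5$ the
set $P$ comes from a measurable perfect matching. The use of matchings and
spectral gap on the sphere follows Grabowski, M\'ath\'e and Pikhurko \cite{GMP},
who build on \cite{LN}. Solving congruences by working outward in an orbit graph
goes back to Robinson \cite{R}.

Up to a null set, the pieces in Theorem~\ref{borel} are finite unions of geodesic
triangles. This cannot happen with three pieces.

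\begin{prop}\label{three}
No piece of a $3$-division of $\Sph^2$ differs by a null set from a finite union
of geodesic triangles.
\end{prop}

Our results fall short of a full answer to the questions of Mycielski and Wagon,
and they concern only the divisibility systems of congruences.

\begin{open}
Is $\Sph^2$ $n$-divisible with Lebesgue measurable pieces when $n=3$, or when
$n \geq 7$ is prime? Is it $4$- or $5$-divisible with Borel pieces?
\end{open}

\section{Preliminaries}

Let $N$ be the north pole. A \define{half-turn} is a rotation through the angle
$\pi$. We identify sets with their characteristic functions, and let the group
ring of $\SO_3$ act on functions by $(gf)(x)=f(g^{-1}x)$. If $T=g_1+\cdots+g_n$,
then the sets $g_iA$ partition $\Sph^2$ exactly when $TA=1$. This equation may be
solved separately on disjoint sets invariant under the $g_i$.

In each construction we have finite groups $K,H \leq \SO_3$ such that
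$L=K \cap H$ has index $2$ in $H$, and a half-turn $t \in H \setminus L$. We put
$\Gamma=\langle K,H\rangle$. Only countably many points have nontrivial
stabilizer in $\Gamma$.

A \define{vertex} is a $K$-orbit in $\Sph^2$, and a \define{half-edge} is an
$L$-orbit. If $e$ is a half-edge then so is $te$. We say that $e$ belongs to the
vertex $Ke$ and \define{leads to} the vertex $Kte$. This defines a graph,
possibly with loops, whose components correspond to the $\Gamma$-orbits. A vertex
is \define{free} if $K$ acts freely on it, and a half-edge is free if $L$ acts
freely on it. A free vertex consists of $[K:L]$ free half-edges.

Let $X$ be the graph defined in the same way from the left action of $\Gamma$ on
itself. Its vertices are the cosets $Kg$ and its half-edges are the cosets $Lg$.
The group $\Gamma$ acts on $X$ on the right, and the component of a point $x$ is
$X/\Gamma_x$, where $\Gamma_x$ is the stabilizer of $x$. If $\Gamma$ is the
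amalgamated product $K *_L H$, then $X$ is a tree \cite{Se}.

\begin{defn}
Let $Y$ be a nonempty set of vertices. The \define{level} of a vertex in a
component meeting $Y$ is its distance from $Y$. We call $Y$ a \define{core} if
every vertex $v$ of positive level is free and has exactly one half-edge leading
to a vertex whose level is at most that of $v$. A half-edge is \define{internal}
if it belongs to a vertex of $Y$ and leads to a vertex of $Y$.
\end{defn}

We will describe solutions of $TA=1$ by assigning a \define{state} to each vertex,
from a finite set of possibilities. For each pair $\{e,te\}$, the states of $Ke$
and $Kte$ must satisfy a condition, called \define{compatibility} across $e$.

\begin{lemma}\label{extend}
Suppose that whenever a half-edge $e$ of a free vertex $v$ leads to $v' \neq v$,
every state of $v'$ is compatible across $e$ with some state of $v$. Then any
assignment of states to a core $Y$ that is compatible across the internal
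half-edges extends to a compatible assignment on all components meeting $Y$. If
the data are Borel, so is the extension.
\end{lemma}

\begin{proof}
Recurse on the level. Each new vertex is joined to the vertices of lower or equal
level by just one half-edge. Give it the least state compatible across that
half-edge, in a fixed Borel linear order.
\end{proof}

\begin{lemma}\label{cores}
Suppose $\Gamma=K *_L H$.
\begin{enumerate}
\item The non-free vertices form a core, whose internal half-edges are exactly
the non-free half-edges.
\item A component in which all vertices are free has a finite core of one of the
following kinds:
\begin{enumerate}
\item one vertex, with no internal half-edge;
\item one vertex, with a single internal half-edge $e$, where $te=e$;
\item a cycle, in which each vertex has exactly two internal half-edges, neither
of them fixed by $t$.
\end{enumerate}
\end{enumerate}
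\end{lemma}

\begin{proof}
Consider a component $X/\Delta$, where $\Delta=\Gamma_x$. The group $\Delta$
consists of rotations about one axis, so it is abelian. A vertex or half-edge is
free exactly when its lifts to $X$ have trivial stabilizer in $\Delta$. Therefore
any nonempty $\Delta$-invariant subtree $X_0$ that contains all vertices with
nontrivial stabilizer projects to a core. The half-edges of $X_0$ project to the
internal ones. Let $\Delta_0 \leq \Delta$ be the subgroup, of index at most $2$,
that preserves both sides of the bipartition of $X$.

For (1), the elements of $\Delta$ that fix a vertex have order dividing $|K|$.
They thus generate a finite cyclic subgroup of $\Delta_0$, which fixes some
vertex. Let $X_0$ be the union of the fixed subtrees of the nontrivial elements
of this subgroup. These subtrees have a common vertex, so $X_0$ is a subtree. It
consists of exactly the vertices and half-edges with nontrivial stabilizer.

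For (2), $\Delta_0$ acts freely without inversions. So it is both free and
abelian, hence trivial or infinite cyclic. If $\Delta$ is trivial, let $X_0$ be a
vertex. If $\Delta_0$ is trivial and $\Delta$ is not, let $X_0$ be the edge
inverted by $\Delta$. Otherwise let $X_0$ be the axis of $\Delta_0$. Being
abelian, $\Delta$ acts on this axis by translations.
\end{proof}

We identify the groups in Sections~\ref{sec:even} and \ref{sec:odd} by comparing
them with hyperbolic reflection groups.

\begin{lemma}\label{coxeter}
Let $n \geq 3$ and $q=\infty$, or let $n \geq 7$ and $q=3$. Let $r,s,t$ be the
half-turns about linearly independent unit vectors $a_1,a_2,a_3$, with
$a_2 \perp a_3$. Suppose that
\[r^2=s^2=t^2=(sr)^n=(st)^2=(rt)^q=1,\]
where the last relation is omitted if $q=\infty$. Suppose also that some ring
homomorphism $\Z[a_1 \cdot a_2, a_1 \cdot a_3] \to \R$ sends $a_1 \cdot a_2$ to
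$\pm\cos(\pi/n)$ and $a_1 \cdot a_3$ to $\pm\cos(\pi/q)$. Then these relations
present $\langle r,s,t\rangle$.
\end{lemma}

\begin{proof}
The relations present the group $W$ generated by the reflections in the sides of
a hyperbolic triangle with angles $\pi/n,\pi/2,\pi/q$. This group has trivial
center. Replacing $a_2$ and $a_3$ by their negatives if necessary, assume both
signs are minus. The maps $-r,-s,-t$ are the reflections
$x \mapsto x-2(x\cdot a_i)a_i$. The homomorphism takes their matrices in the
basis $(a_i)$ to the generators of the geometric representation of $W$, which is
faithful by Tits's theorem \cite[Section 5.4]{H}. A word that is trivial in
$\SO_3$ is therefore $\pm I$ in this representation. So it is central in $W$, and
hence trivial.
\end{proof}

\section{Borel divisions into an even number of pieces}\label{sec:even}

Let $n=2m$ with $m \geq 3$. Let $\rho$ be the rotation that increases longitude by
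$2\pi/n$, and let $s$ be the half-turn about the point $w$ of the equator with
longitude $0$. Then $s\rho$ is the half-turn about the point $w'$ of the equator
with longitude $-\pi/n$. Let $R$ be the open hemisphere centered at $w$, and let
$C$ be its boundary. Choose a point of $C$ whose inner product with $w'$ is
transcendental, and let $t$ be the half-turn about it. Put
\[K=\langle \rho,s\rangle,\qquad H=\{1,s,t,st\},\qquad L=\{1,s\}.\]
Apply Lemma~\ref{coxeter} with $r=s\rho$ and $q=\infty$, sending the
transcendental number to $1$. It gives $\Gamma=K *_L H$. Define
\[\alpha=\sum_{i=0}^{m-1}\rho^i,\qquad
\beta=s+\sum_{i=1}^{m-2}\rho^i+s\rho^{m-1},\qquad T=\alpha+t\beta.\]
Thus $T$ is a sum of $n$ rotations.

Let $P$ be the lune of points with longitude in $(-\pi/2,-\pi/2+2\pi/n)$. We have
$s\rho^iP=\rho^{m-1-i}P$, so $\alpha P=\beta P=R$ outside $\Gamma C$. Since $tR$
is the opposite hemisphere,
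\begin{equation}\label{lune}
TP=1 \quad\text{on } \Sph^2 \setminus \Gamma C.
\end{equation}

To deal with the remaining orbits, define a state of a vertex $v$ to be a set
$B \subset v$ for which $\alpha B$ and $\beta B$ take only the values $0$ and $1$.
Its \define{pattern} on a half-edge $e \subset v$ is
$(\alpha B \cap e,\beta B \cap e)$. Call two states compatible across $e$ if
their patterns on $e$ and $te$ have the form
\[(a,b) \quad\text{and}\quad (t(e\setminus b),\,t(e\setminus a)).\]
This says that $(\alpha A)(x)+(\beta A)(tx)=1$ for all $x \in e \cup te$, where
$A$ is the union of the states. So the union of a compatible assignment solves
$TA=1$. Since $\rho^iy$ and $s\rho^iy$ lie in the same half-edge, every pattern
$(a,b)$ of a state has $|a|=|b|$. We call $(e,e)$ \define{full} and
$(\emptyset,\emptyset)$ \define{empty}.

\begin{lemma}\label{patterns}
Let $v$ be a free vertex.
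\begin{enumerate}
\item If $e$ is a half-edge of $v$ and $a,b \subset e$ have the same size, then
some state of $v$ has pattern $(a,b)$ on $e$.
\item Given two distinct half-edges of $v$, we may prescribe independently
whether each is full or empty.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e=\{x,sx\}$. The state $\emptyset$ is empty on every half-edge. The state
$\{x\}$ has pattern $(\{x\},\{sx\})$ on $e$. Since $m \geq 3$, the state
$\{\rho^{-1}x\}$ has pattern $(\{x\},\{x\})$ on $e$. Finally,
$B_x=\{x,s\rho^{m-1}x\}$ satisfies
\[\alpha B_x=\beta B_x=\bigcup_{0 \leq i<m}L\rho^ix,\]
so it is full on $e$. As $x$ may be either point of $e$, this proves (1).

The state $B_x \cup B_{\rho^mx}$ is full on every half-edge. Let $0<j<2m$. To make
$e$ full and $L\rho^jx$ empty, use $B_x$ if $j \geq m$ and $B_{\rho^{1-m}x}$ if
$j<m$. This proves (2).
\end{proof}

By part (1), Lemma~\ref{extend} applies. Part (2) gives a way to start. Suppose
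$Y$ is a core of free vertices, each having exactly two internal half-edges, none
of which is fixed by $t$. Fix a Borel linear order on the half-edges, and make an
internal half-edge $e$ full if $e<te$ and empty otherwise. This yields a
compatible assignment on $Y$, which is Borel if $Y$ is. We call this
\define{orienting} $Y$.

\begin{proof}[Proof of Theorem~\ref{borel} for even $n$]
Let $Q$ be the set of points that have nontrivial stabilizer or lie on two
distinct circles of the form $gC$ with $g \in \Gamma$. This set is countable and
invariant. By \eqref{lune}, it is enough to find Borel solutions on $Q$ and on
$\Gamma C \setminus Q$.

For $Q$ we show that every orbit has a solution. The non-free vertices are
$\{\pm N\}$, $Kw'$ and $Kw$. The only non-free half-edges are $\{w\}$ and
$\{-w\}$, which belong to $Kw$ and are exchanged by $t$. Give $\{\pm N\}$ and
$Kw'$ the state $\emptyset$, and give $Kw$ the state $\{w\}$. The last is a state
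because the points $\rho^{\pm i}w$, with one sign chosen for each $0 \leq i<m$,
are distinct. It is full on $\{w\}$ and empty on $\{-w\}$. So
Lemmas~\ref{cores}(1) and \ref{extend} give a solution on the orbits of these
vertices.

In any other orbit, take a core from Lemma~\ref{cores}(2). In case (a), use any
state. In case (c), orient the core. In case (b), write $e=\{x,sx\}$. If $tx=x$,
use a state with pattern $(\{x\},\{sx\})$ on $e$. If $tx=sx$, use one with pattern
$(\{x\},\{x\})$. In both cases the state is compatible with itself across $e$. Now
apply Lemma~\ref{extend}. The resulting solution on $Q$ is countable, hence
Borel.

Next let $x \in C \setminus Q$, and identify the component of $x$ with the tree
$X$. Since $x \notin Q$,
\[gx \in C \iff gC=C \iff gs=sg \iff Lgs=Lg.\]
So the half-edges contained in $C$ are those of the subtree of $X$ fixed by $s$.
The centralizer of $s$ in $K$ is $L \cup L\rho^m$, so each vertex of this subtree
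has exactly two half-edges in $C$. Thus the vertices that meet $C \setminus Q$ form
a Borel core, which is a line in each component. Orient this core and apply
Lemma~\ref{extend} to obtain a Borel solution on $\Gamma C \setminus Q$.
\end{proof}

\section{Borel divisions into an odd composite number of pieces}\label{sec:odd}

Let $n \geq 9$ be odd. A hemisphere is no longer a union of pieces, so we look for
a single piece with an extra symmetry.

Put $\epsilon=\pi/(2n)$, and now let $\rho$ be the rotation that increases
longitude by
\[\pi-2\epsilon=\frac{n-1}{2}\cdot\frac{2\pi}{n}.\]
It has order $n$. Let $r$ be the half-turn about the point $u$ of the equator with
longitude $0$. Then $s=\rho r$ is the half-turn about the point $w$ of the equator
with longitude $\pi/2-\epsilon$. Define $\phi \in (0,\pi/4)$ by
$\sin\phi\cos\epsilon=1/2$. Let $p'$ and $p=\rho p'$ be the points at distance
$\phi$ from $N$ with longitudes $\epsilon$ and $\pi-\epsilon$, and let $t'$ and $t$
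be the half-turns about them. Then
\[p\cdot w=0,\qquad p \cdot u=-\tfrac12,\qquad rp=-p'.\]
It follows that
\[st=ts,\qquad (rt)^3=1,\qquad t'=rtr=\rho^{-1}t\rho.\]
Put $K=\langle r,s\rangle$, $H=\{1,s,t,st\}$ and $L=\{1,s\}$.

\begin{lemma}\label{rhombi}
There is an $H$-invariant Borel set $P \subset \Sph^2 \setminus \Gamma N$ that
meets every $\langle\rho\rangle$-orbit outside $\Gamma N$ in exactly one point.
\end{lemma}

\begin{proof}
The group $G=\langle r,t\rangle$ has order $6$, and its involutions are $r,t,t'$.
Let $\ell$ be the meridian arc from $N$ to $tN$, and $\ell'$ the meridian arc from
$N$ to $t'N$. Their midpoints are $p$ and $p'$, and $\rho\ell'=\ell$.

The $G$-images of $\ell$ and $\ell'$ form a hexagon $\Pi$ with corners $GN$. One
half of $\Pi$ runs from $N$ to $t'N$ along longitude $\epsilon$. It continues along
the arc $t'\ell$, whose midpoint is $t'p=p'-p=u$, to $rt'N$, and then runs along
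longitude $-\epsilon$ to $-N$. The other half is its mirror image in the plane
$u^\perp$. Since $2\phi<\pi/2$, both latitude and longitude are strictly monotone
along $t'\ell$. Hence each circle of latitude meets $\Pi$ in two points, with
longitudes $\lambda$ and $\pi-\lambda$, where $|\lambda| \leq \epsilon$. Equality
holds only for the circles that meet $\ell'$ or $r\ell'$. In particular $\Pi$ is a
simple closed curve. Each involution of $G$ is a half-turn about the midpoint of a
side, so it exchanges the two complementary regions of $\Pi$.

Let $F$ consist of the six corners and the six midpoints
$\pm p,\pm p',\pm u$. We define $\delta \colon \Sph^2 \setminus F \to \{\pm1\}$ so
that
\begin{equation}\label{odd}
\delta(gx)=-\delta(x) \quad\text{for } g \in \{r,t,t'\}.
\end{equation}
Give $\delta$ opposite values on the two complementary regions. The set
$\Pi \setminus F$ consists of twelve open arcs, which $G$ permutes freely in two
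orbits. Put $\delta=1$ on the arc from $N$ to $p$ and $\delta=-1$ on the arc from
$N$ to $p'$, and extend by \eqref{odd}. Since $\rho t'=t\rho$, we have
$\delta(\rho x)=-\delta(x)$ for all $x \in \ell' \setminus F$. Applying $r$ as
well, we see that whenever $|\lambda|=\epsilon$, the two points of $\Pi$ on the
circle of latitude have opposite signs or lie in $F$.

Define
\[P_0=\{x : x \notin F,\ \rho^{-1}x \notin F,\text{ and }
\delta(x)=\delta(\rho^{-1}x)\}.\]
This set is $H$-invariant, by \eqref{odd} and the identities
$\rho^{-1}t=t'\rho^{-1}$, $s=r\rho^{-1}$ and $\rho^{-1}s=r$.

Consider a $\langle\rho\rangle$-orbit disjoint from $F$. It consists of $n$ equally
spaced points on a circle of latitude. The two points of $\Pi$ cut this circle
into arcs whose lengths are between $(n-1)/2$ and $(n+1)/2$ times the spacing. At
the extremes, the orbit contains either neither endpoint, or both with opposite
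signs. So one of the signs occupies a block of exactly $(n-1)/2$ consecutive
points. As $\rho$ shifts by $(n-1)/2$ places, this block is disjoint from its
image. The one point lying in neither is the only point of $P_0$ in the orbit.

There are four $\langle\rho\rangle$-orbits that contain midpoints, namely those of
$p,-p,u,-u$. In each of them, each sign occupies a block of at most $(n-1)/2$
consecutive points, so $P_0$ misses them. The orbits of $u$ and $-u$ consist of
the points of the equator whose longitudes are the even and the odd multiples of
$\pi/n$, respectively. So each of the four orbits contains exactly one point of
the $H$-invariant set $\{\pm p,\pm w\}$. Take
$P=(P_0 \cup \{\pm p,\pm w\}) \setminus \Gamma N$.
\end{proof}

We next describe the component of the vertex $o=\{\pm N\}$. Levels are measured
from $o$. Call a half-edge \define{downward} if it leads to a lower level. Call it
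\define{private} if it leads to a vertex of higher level that has only one
downward half-edge.

\begin{lemma}\label{layers}
In the component of $o$, every vertex $v \neq o$ is free and has a private
half-edge. The only half-edge of $o$ is private. If $v$ has a unique downward
half-edge $Lx$, then $L\rho^ix$ is private whenever
$i \not\equiv 0,\pm1,\pm2 \pmod n$.
\end{lemma}

\begin{proof}
The number $2(u\cdot w)^2-1=\cos(\pi-2\epsilon)$ is a Galois conjugate of
$\cos(2\pi/n)$, so $u\cdot w$ is conjugate to $\pm\cos(\pi/n)$. By
Lemma~\ref{coxeter} with $q=3$, the group $\Gamma$ is isomorphic to the symmetry
group of the tiling of the hyperbolic plane by equilateral triangles, $n$ at each
vertex. Here $K$ is the stabilizer of a vertex and $H$ is the stabilizer of an
edge. So $X$ is the graph of this tiling. As $\rho=sr$ corresponds to a rotation
by $\pm 2\pi/n$, the half-edges at $Kg$ are, in cyclic order, $L\rho^ig$ for
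$i \in \Z/n\Z$.

The stabilizer $\Gamma_N$ is abelian and contains $\rho$. So it fixes the base
vertex, which is the unique fixed point of $\rho$ in the hyperbolic plane. Thus
$\Gamma_N \subset K$, and so $\Gamma_N=\langle\rho\rangle$. This group acts freely
on the other vertices and preserves distance from the base vertex. It therefore
suffices to check the remaining claims in $X$.

Build the tiling outward from the $n$ triangles at the base vertex. At each stage
we have a triangulated disc. Each boundary vertex has two neighbors on the
boundary and one or two in the interior. Attach a triangle to every boundary edge,
and at each boundary vertex insert a fan of triangles to bring its degree up to
$n$. The fan adds $n-5$ or $n-6$ new vertices, and the larger disc has the same
property. The union of the discs is a simply connected triangulated surface with
all degrees $n$, so it is the tiling, and the boundaries are the levels.

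Around a vertex, then, the one or two downward half-edges are flanked by two that
stay on the same level. These are flanked by two leading to the tips of the
attached triangles. The remaining ones lead into the fan and are private.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{borel} for odd $n$]
Let $d$ be a divisor of $n$ with $3 \leq d \leq n/3$, and let $J$ be the subgroup
of $\Z/n\Z$ generated by $d$. Since $d$ is odd, there is a union $I$ of cosets of
$J$ such that $2 \in I$ and the sets $J$, $I$, $-I$ partition $\Z/n\Z$. Put
\[T_0=\sum_{j \in J}\rho^j+(1+s)\sum_{i \in I}\rho^i,\qquad
T=T_0+(1+s)\rho^2(t-1).\]
So $T$ is the sum of $n$ rotations obtained from $T_0$ by replacing $\rho^2$ and
$s\rho^2$ with $\rho^2t$ and $s\rho^2t$. Since $s\rho^i=\rho^{-i}s$ and $I+J=I$,
\begin{equation}\label{two}
T_0(1+s\rho^j)=\sum_{g \in K}g \qquad\text{for every } j \in J.
\end{equation}

The set $P$ of Lemma~\ref{rhombi} satisfies $sP=tP=P$. Hence
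$TP=T_0P=\sum_{i \in \Z/n\Z}\rho^iP=1$ outside $\Gamma N$. It remains to find a
solution $A$ on the countable set $\Gamma N$.

Let $x_1=tN$ and $x_{k+1}=ts\rho^4x_k$. By Lemma~\ref{layers} and induction, $x_k$
lies in the unique downward half-edge of a vertex of level $k$. Begin by putting
$A_0=\{x_k : k \geq 1\}$ into $A$. Then treat the vertices $v \neq o$ in order of
level. When we reach $v$, the part of $A$ already in $v$ will either be empty, or
be contained in a half-edge that is the unique downward half-edge of $v$. Proceed
as follows.
\begin{itemize}
\item If this part is empty, choose a private half-edge $e$ of $v$ and add
$e \cup te$ to $A$.
\item If it is a single point $x$, add $y=s\rho^dx$ and $ty$ to $A$. The half-edge
$Ly=L\rho^dx$ is private.
\item If it is a whole half-edge, do nothing.
\end{itemize}
Points are passed upward only through private half-edges, so a vertex receives
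points from at most one other vertex. No point is passed to the vertex of
$x_{k+1}$, because $L\rho^dx_k \neq L\rho^4x_k$, and none is passed to the vertex
of $x_1$. So the recursion proceeds as described.

In the end $A$ misses $o$, and meets every other vertex in a set $\{x,s\rho^jx\}$
with $j \in \{0,d\}$. By \eqref{two}, we have $T_0A=1-\{\pm N\}$ on $\Gamma N$. The
set $A \setminus A_0$ is $t$-invariant, while $tA_0=\{N\}+s\rho^4A_0$. Therefore
\[(t-1)A=\{N\}+(s\rho^4-1)A_0.\]
Finally, $(1+s)\rho^2(s\rho^4-1)=(1+s)(s-1)\rho^2=0$, so
\[TA=T_0A+(1+s)\rho^2\{N\}=T_0A+\{\pm N\}=1 \quad\text{on } \Gamma N.\]
Thus $P \cup A$ is a Borel solution on the whole sphere.
\end{proof}

\section{Measurable divisions from perfect matchings}

In this section we prove Theorem~\ref{measurable}. For each of the two values of
$n$ we specify $K$, $H$, $t$, and three elements $c,\sigma,h \in K$.

For $n=4$, let $\rho$ be the quarter-turn about $N=(0,0,1)$. Let $s$ and $t$ be the
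half-turns about $w=(1,0,0)$ and $(0,1,2)$. Put $K=\langle\rho,s\rangle$ and
$H=\{1,s,t,st\}$, so that $L=\{1,s\}$. Let $c=\rho^2$, $\sigma=s$ and $h=\rho$.

For $n=5$, let $K$ be the rotation group of a regular dodecahedron. It acts as the
alternating group on the five inscribed cubes, which we number $1,\ldots,5$. Take
the edges of cube $1$ parallel to the coordinate axes, and let $H$ be the rotation
group of this cube. Then $L$ is the stabilizer of cube $1$ in $K$. Let $t$ be the
half-turn about $(1,1,0)$. Let $c=(1\,2\,3)$ and $\sigma=(2\,3)(4\,5)$, and let $h$
take cube $1$ to cube $4$.

In both cases $c$ has order $n-2$, and the terms of
\begin{equation}\label{cosets}
\gamma+(1+\sigma)h, \qquad\text{where } \gamma=1+c+\cdots+c^{n-3},
\end{equation}
represent the $n$ left cosets of $L$ in $K$. We will solve $TA=1$ for
\[T=\gamma+(1+\sigma)ht.\]

Amalgams of finite rotation groups like the following are well known (see
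\cite{RS,PS}), but a direct proof is short.

\begin{lemma}\label{amalgam}
In both cases $\Gamma=K *_L H$.
\end{lemma}

\begin{proof}
Every element of $K *_L H$ is conjugate to an element of $K$ or of $H$, or to a
product $k_1t\cdots k_mt$ with $m \geq 1$ and $k_i \in K \setminus L$. We must show
that no such product is the identity rotation. Represent rotations by quaternions,
with reduced trace $\tr$ and norm $\Nm$.

For $n=4$, work in the order $\Z[\qi,\qj,\qk]$. Represent $t$ by $\tau=\qj+2\qk$,
whose norm is the prime $\nu=5$. The elements of $K \setminus L$ are represented
by $q=1\pm\qk$, $\qk$, $\qj$, $\qi\pm\qj$. For each of these, $\tr(q\tau)$ is
$\pm2$ or $\pm4$.

For $n=5$, let $\varphi$ be the golden ratio, and work in the $\Z[\varphi]$-order
spanned by the binary icosahedral group. Represent $t$ by $\tau=\qi+\qj$, whose
norm $\nu=2$ is prime in $\Z[\varphi]$. The elements of $K \setminus L$ are
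represented by units $q$ such that the coordinates of $2q$ are
$0,\pm1,\pm\varphi,\pm\varphi^{-1}$ in some order. These four numbers are distinct
modulo $2$, and $-\tr(q\tau)$ is the sum of two of them.

So in both cases $\nu \nmid \tr(q\tau)$. Now let $z=q_1\tau\cdots q_m\tau$. The
identity $\tau q\tau=\tr(q\tau)\tau-\nu\bar q$ gives
$\tr z \equiv \prod_i\tr(q_i\tau) \not\equiv 0 \pmod\nu$, whereas
$\nu \mid \Nm z$. Hence $(\tr z)^2 \neq 4\Nm z$, so $z$ is not real and represents
a nontrivial rotation.
\end{proof}

\begin{lemma}\label{orbitwise}
The equation $TA=1$ has a solution on every $\Gamma$-orbit.
\end{lemma}

\begin{proof}
A state of a vertex $v$ is now a pair $(B,B')$ of subsets of $v$ with
$\gamma B+(1+\sigma)hB'=v$. Its pattern on a half-edge $e$ is
$(B\cap e,B'\cap e)$. Two states are compatible across $e$ if their patterns on
$e$ and $te$ have the form $(a,b)$ and $(tb,ta)$. Given a compatible assignment,
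let $A$ be the union of the sets $B$. Then $tA$ is the union of the sets $B'$, and
so $TA=1$.

Let $e$ be a half-edge of a free vertex, and let $a,b \subset e$ be arbitrary. By
\eqref{cosets},
\[B=a \cup c(e\setminus a),\qquad B'=b \cup h^{-1}\sigma h(e\setminus b)\]
is a state with pattern $(a,b)$ on $e$. So Lemma~\ref{extend} applies. In a core
from Lemma~\ref{cores}(2), each vertex has a half-edge $e$ that is not internal,
and we give it the state $(e,e)$. All internal patterns are then
$(\emptyset,\emptyset)$, which is compatible.

By Lemma~\ref{cores}(1), it remains to assign states to the non-free vertices,
compatibly across the non-free half-edges. Note that a vertex on which $\sigma$
acts freely has a state $(\emptyset,B')$, where $hB'$ contains one point from each
$\sigma$-orbit.

Suppose $n=4$. The non-free half-edges are $\{w\}$ and $\{-w\}$, and $t$ exchanges
them. Give the vertex $\{\pm w,\pm\rho w\}$ the state $(\{w\},\{-w\})$. On the
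other two non-free vertices $\sigma$ acts freely.

Suppose $n=5$. The non-free vertices consist of the $12$ face centers, the $30$
edge midpoints, and the $20$ corners of the dodecahedron, projected to the sphere.
The non-free half-edges are the set $e_0$ of six face centers of cube $1$, and two
tetrahedra whose union is the set $E$ of corners of cube $1$. Both $e_0$ and $E$
are $t$-invariant.

On the $12$ face centers $\sigma$ acts freely. The $30$ edge midpoints are
partitioned by the face centers of the five cubes, so we can give this vertex the
state $(e_0,e_0)$.

Each of the $20$ corners belongs to exactly two cubes. The fixed points $\pm y$ of
$c$ belong to cubes $4$ and $5$, and $\sigma y=-y$. Put $x=h^{-1}y \in E$ and
$B'=\{x\}$, so that $(1+\sigma)hB'=\{\pm y\}$. The other $18$ corners form six
$c$-orbits. None of these lies inside $E$, since no corner belongs to all of cubes
$1$, $2$ and $3$. As $tx \in E$ and $\pm y \notin E$, we can choose a set $B$
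consisting of one point from each of the six orbits, with $B \cap E=\{tx\}$. Then
$(B,B')$ is a state, and $B' \cap E=t(B \cap E)$, as required.
\end{proof}

We use three results from the literature. Let $\mu$ be normalized Lebesgue measure
on $\Sph^2$.
\begin{itemize}
\item (Bourgain--Gamburd \cite[Theorem 1]{BG}.) If finitely many rotations with
algebraic entries generate a dense subgroup of $\SO_3$, then there is $\kappa>0$
such that, for every measurable $U$, one of these rotations $g$ satisfies
$\mu(gU \setminus U) \geq \kappa\mu(U)(1-\mu(U))$.
\item (Cs\'oka--Lippner \cite[Theorem 4.2 and Section 3]{CL}.) Consider an
$n$-regular probability measure preserving Borel graph, with $n \geq 3$. Suppose
that for some $c_0>0$, the edges leaving any vertex set of measure $a$ have
measure at least $c_0a(1-a)$. Suppose also that at least $n+1$ edges leave every
finite set of odd size greater than $1$. Then there is a Borel matching covering
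almost every vertex. (Their Section 3 is written for Bernoulli graphings, but the
deduction from Theorem 4.2 uses only these hypotheses.)
\item (\cite[Lemma 3.4 and Section 6]{CMU}.) An acyclic locally finite Borel graph
on a Polish space, with all degrees at least $3$, has a Borel perfect matching on
an invariant comeager Borel set.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{measurable}]
Let $Z$ be the cocountable set on which $\Gamma$ acts freely. By
Lemma~\ref{amalgam}, our graph on $Z/K$ is an acyclic $n$-regular measure
preserving Borel graph. A set of $k \geq 3$ vertices has at least
$(n-2)k+2 \geq n+1$ edges leaving it.

The group $\Gamma$ contains a nonabelian free group, so it is dense in $\SO_3$. Its
generators $K \cup \{t\}$ have algebraic entries. If $U \subset Z$ is measurable
and $K$-invariant, then the measure of the edges leaving $U/K$ is a fixed multiple
of $\mu(tU\setminus U)$. This is at least $\kappa\mu(U)(1-\mu(U))$ by the theorem
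of Bourgain and Gamburd. So the theorem of Cs\'oka and Lippner gives a Borel
perfect matching over an invariant conull Borel set $Z_1 \subset Z$. There is also
one over an invariant comeager Borel set $Z_2 \subset Z$. Use the first on $Z_1$
and the second on $Z_2 \setminus Z_1$.

Let $P$ be the union of the half-edges in this matching. Then $P$ is Borel,
$tP=P$, and $P$ meets each vertex in $Z_1 \cup Z_2$ in exactly one half-edge. By
\eqref{cosets}, we have $TP=1$ on $Z_1 \cup Z_2$. On the remaining orbits choose
solutions using Lemma~\ref{orbitwise}. These orbits form a set that is null and
meager, so the resulting solution is Lebesgue and Baire measurable.
\end{proof}

\section{An obstruction for three pieces}

The case of three pieces is special because any two rotations are inverted by a
common half-turn.

\begin{proof}[Proof of Proposition~\ref{three}]
Suppose $A,aA,bA$ partition $\Sph^2$. Let $\iota$ be a half-turn whose axis is
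perpendicular to the axes of $a$ and $b$. Then $\iota a\iota=a^{-1}$ and
$\iota b\iota=b^{-1}$. So for $B=\iota A$, the sets $B,a^{-1}B,b^{-1}B$ also
partition $\Sph^2$.

Suppose that, up to a null set, $A$ is a finite union of geodesic triangles. We
may take their interiors to be disjoint. Then $A$ has a Lebesgue density
$\vartheta(x)$ at every point $x$, and
$\vartheta(x)+\vartheta(a^{-1}x)+\vartheta(b^{-1}x)=1$. Let $\omega(x)$ be the
image of $\vartheta(x)$ in $\R/\frac12\Z$. The function $\omega$ vanishes except at
corners of the triangles, and
\[\sum_{x \in \Sph^2}\omega(x)
=\sum_{x \in B}\bigl(\omega(x)+\omega(a^{-1}x)+\omega(b^{-1}x)\bigr)=0.\]
On the other hand, the angles of a spherical triangle add up to its area plus
$\pi$. So $\sum_x\omega(x)$ is the area of $A$ divided by $2\pi$. This is $2/3$,
which is nonzero in $\R/\frac12\Z$, a contradiction.
\end{proof}

\end{document}
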